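\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=.9in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Ham}{\mathcal H}
\newcommand{\h}{\mathbf h}
\newcommand{\e}{\varepsilon}
\newcommand{\err}{\mathsf e}
\newcommand{\ff}{\mathsf f}
\newcommand{\fg}{\mathsf g}
\newcommand{\Rel}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{Gaussian Limit for the Equilibrium Six Vertex Model with Rare Corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the disordered six vertex model on an $L\times L$ square, with all four sides fixed and corner weight $\gamma/L$. For domain wall and for general non-frozen boundary conditions, we prove a functional central limit theorem for the height function. This is the equilibrium counterpart of the stochastic telegraph equation limit. Sending $\gamma\to\infty$ afterwards, with suitable boundary conditions, we obtain the inhomogeneous Gaussian free field around any smooth non-frozen limit shape.
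\end{abstract}
\maketitle

\section{Introduction}

A six vertex configuration on $\{1,\dots,L\}^2$ declares each edge occupied ($1$) or empty ($0$), so that at every vertex the left and bottom edges carry the same total as the right and top edges. A vertex has weight $a$ if its four edges agree, $b$ if a single path goes straight through it, and $c$ if a single path turns there. A vertex of the last kind is a \emph{corner}. We fix the $4L$ boundary edges and sample a configuration with probability proportional to the product of its weights.

Rows $r$ and columns $k$ are called \emph{lines}. The edges of a line $\ell$ are numbered $s=0,\dots,L$ rightward or upward, and have states $n_\ell(s)$. The \emph{type} of $\ell$ is $\tau=(\tau_0,\tau_1):=(n_\ell(0),n_\ell(L))$. The height function is
\[
H(x,y):=\sum_{k\le x}n_k(y)-\sum_{r\le y}n_r(0),
\]
and $H_L(x,y):=H(Lx,Ly)$ is interpolated piecewise linearly on $[0,1]^2$.

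The phase of the model is determined by $\Delta=(a^2+b^2-c^2)/(2ab)$. In the disordered phase $|\Delta|<1$, the fluctuations around a curved limit shape are expected to form an inhomogeneous Gaussian Free Field (GFF). This picture comes from dimers \cite{Ken01,KO07,Ken08}, which cover $\Delta=0$. For interacting weights, GFF limits have been proved around flat shapes: for small $\Delta$ in \cite{GMT17}, for $-1\le\Delta\le-\frac12$ in \cite{DKLM26}, and in simply connected domains in \cite{ADHLM26}. The preprint \cite{Ope26} treats the full plane for $a=b=1$ and $0<c\le2$. Domain wall limit shapes are announced in \cite{Buf26}.

For $\Delta\ge1$ the weights can be made stochastic \cite{GS92,BCG16}, and with two free sides the model is a Markov chain. Borodin and Gorin \cite{BG19} studied it with corner weights of order $1/L$. They conjectured that its fluctuations solve a stochastic telegraph equation for general boundary data. Shen and Tsai \cite{ST19} proved this; a second proof is in the final version of \cite{BG19}, and \cite{Lin20} treats higher spin. These proofs rely on a martingale, which is lost once the weights are not stochastic or the outgoing sides are fixed.

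Much less is known for the equilibrium model in this scaling. Gorin and Liechty \cite[Section 1.3]{GL23} raise the problem of understanding domain wall limits as $\Delta\to1$. Gorin \cite{Gor24} has reported on limit shapes with rare corners, and we claim no priority for the law of large numbers below. At $c=0$ the domain wall model becomes a Mallows permutation, whose height function is asymptotically Gaussian \cite{BC24}.

Here we determine the fluctuations in the whole disordered range of the scaling:
\begin{equation}\label{scaling}
c=\gamma/L,\qquad b=1,\qquad a=1+\kappa c,\qquad \gamma>0\text{ and }\kappa\in(-1,1)\text{ fixed}.
\end{equation}
Note that $\Delta=1-(1-\kappa^2)c^2/(2a)$. Let $p^L_\tau(y)$ and $q^L_\tau(x)$ be the indicators that row $\lceil Ly\rceil$ and column $\lceil Lx\rceil$, respectively, have type $\tau$. Call $\mathbf g\in C^2([0,1]^2)$ \emph{non-frozen} if $\partial_x\mathbf g$ and $-\partial_y\mathbf g$ take values in $(0,1)$.

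\begin{defn}\label{d:adm}
A sequence of boundary conditions is \emph{admissible} if as many paths enter as exit, $(p^L,q^L)$ converges weakly to some $(p,q)$, and one of the following holds.
\begin{itemize}
\item[(A)] (Domain wall.) All rows have type $(1,0)$ and all columns have type $(0,1)$.
\item[(B)] On the boundary, $|H_L-L\mathbf g|\le L^{1-\alpha}$ for some $\alpha>0$ and some non-frozen $\mathbf g$. The fraction of lines with $\tau_0\neq\tau_1$ is bounded away from zero.
\end{itemize}
\end{defn}

The weak convergence always holds along subsequences. The last condition in (B) forces order $L$ corners.

In the continuum, a row is a pair $r=(y,\tau)$ with measure $dr=p_\tau(y)dy$, and a column is a pair $k=(x,\tau)$ with $dk=q_\tau(x)dx$. We write $d\ell$ for the sum of these measures. Each line is parametrized by $s\in[0,1]$, and a prime means $\partial_s$. When a row and a column appear together, both are evaluated at their crossing. A bar denotes the average over the type of the crossing line.

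Each line carries a density $\rho_\ell(s)$ and a conjugate variable $\theta_\ell(s)$. Set
\[
w:=\sqrt{\rho(1-\rho)},\qquad \phi^\pm:=we^{\pm\theta},\qquad \psi:=\theta_r-\theta_k,
\]
\[
\Ham(\rho_r,\rho_k,\psi):=2\gamma w_rw_k\cosh\psi+\gamma\kappa\big(\rho_r\rho_k+(1-\rho_r)(1-\rho_k)\big).
\]
With subscripts on $\Ham$ denoting derivatives, the limit shape is described by
\begin{equation}\label{ham}
\rho_r'=\overline{\Ham_\psi},\qquad \rho_k'=-\overline{\Ham_\psi},\qquad \theta_\ell'=-\overline{\Ham_{\rho_\ell}},\qquad \rho_\ell(0)=\tau_0,\quad\rho_\ell(1)=\tau_1 .
\end{equation}
A solution is \emph{regular} if $\rho,\phi^\pm$ are uniformly bounded and Lipschitz along lines and $w^2\ge s(1-s)/C$. The two kinds of corners have densities $j^\pm:=\gamma\phi_r^\pm\phi_k^\mp$. Put $j:=j^++j^-=\Ham_{\psi\psi}$ and $u:=j^+-j^-=\Ham_\psi$.

Let $\mathcal V$ be the space of bounded functions $v(r,k)$ with $\int v\,dk=\int v\,dr=0$. For $v\in\mathcal V$, define
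\[
\eta_r(x):=\int_{k\le x}v\,dk,\qquad \eta_k(y):=-\int_{r\le y}v\,dr,\qquad h_v(x,y):=\int_{k\le x}\eta_k(y)\,dk,
\]
and, with $\eta=(\eta_r,\eta_k)$,
\begin{equation}\label{Q}
Q(v):=\iint\Big(\frac{(v-\Ham_{\psi\rho}\cdot\eta)^2}{j}-\eta\cdot\Ham_{\rho\rho}\,\eta\Big)\,dr\,dk .
\end{equation}

\begin{thm}\label{t:main}
Assume \eqref{scaling} and admissible boundary conditions. Then \eqref{ham} has a regular solution, unique up to adding a constant to $\theta$, and $L^{-1}\Ex H_L$ converges uniformly to
$\h(x,y):=\int_{k\le x}\rho_k(y)\,dk-\int_{r\le y}\tau_0\,dr$. Moreover,
\[
L^{-1/2}(H_L-\Ex H_L)\Longrightarrow U\qquad\text{in }C([0,1]^2),
\]
where $U$ is the centered Gaussian field such that, for smooth $G$,
\begin{equation}\label{var}
\operatorname{Var}\iint GU=\sup_{v\in\mathcal V}\Big\{2\iint Gh_v-Q(v)\Big\}.
\end{equation}
In case (A) we also have $\Ex H_L=L\h+O(L^{1/4})$.
\end{thm}

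\begin{rmk}
In case (A), $v=-\partial_{xy}h_v$ and $\eta=(-\partial_yh_v,\partial_xh_v)$. The first term of \eqref{Q} is then the action of a telegraph equation driven by white noise of variance $j$. The second term is a positive Dirichlet form. For $\kappa=0$, the theorem describes the corner sums of $L\times L$ alternating sign matrices in which each entry $-1$ has weight $\gamma^2/L^2$.
\end{rmk}

The Dirichlet form dominates when $\gamma$ is large. Define the surface tension $\mathfrak s(\xi_1,\xi_2):=-\gamma^{-1}\Ham(-\xi_2,\xi_1,0)$, which does not depend on $\gamma$.

\begin{thm}\label{t:gff}
Let $\h_\infty$ be smooth and non-frozen, with $\h_\infty(0,0)=0$ and $\operatorname{div}\nabla\mathfrak s(\nabla\h_\infty)=0$ on a neighborhood of $[0,1]^2$. For each large $\gamma$ there are admissible boundary conditions whose limits $\h_\gamma,U_\gamma$ behave as follows when $\gamma\to\infty$. The shapes $\h_\gamma$ converge to $\h_\infty$ in $C^2$. Tested against smooth functions, $\sqrt\gamma\,U_\gamma$ converges in law to the GFF whose covariance is the Dirichlet Green function of $-\operatorname{div}(\nabla^2\mathfrak s(\nabla\h_\infty)\nabla)$.
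\end{thm}

Theorem \ref{t:gff} is an iterated limit, so it does not settle the GFF conjecture at fixed weights. We also do not treat $|\kappa|\ge1$.

In place of the martingale we use an exact equation of motion for operators that create or destroy a path. Its classical limit \eqref{mat} is an anisotropic form of the model of \cite{FR86}. Correlations of centered operators obey a hierarchy, in the spirit of \cite{PPS17}. The difficulty is to close it. These operators are not random variables, so concentration does not directly make them small. We show that they lie in the ideal generated by centered corner counts and the equation of motion, up to small errors. Concentration of the corner counts then suffices. For that we use the permanent-type inequality of \cite{AO17,SV17}. Uniqueness for \eqref{ham} follows the monotonicity argument of \cite{LL07}.

\section{Preliminary}

Constants $C$ may depend on $\gamma,\kappa$ and the sequence of boundary conditions, but not on $L$, which is large. In case (A) set $\alpha=1$.

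\begin{lem}\label{l:conc}
The Hessian $\Ham_{\rho\rho}$ is negative definite. For $\rho\in(0,1)^2$ and $\hat\rho\in[0,1]^2$,
\[
\Ham(\hat\rho,\psi)\le\Ham(\rho,\psi)+\Ham_\rho(\rho,\psi)\cdot(\hat\rho-\rho)-C^{-1}\min(w_r,w_k)\,|\hat\rho-\rho|^2 .
\]
\end{lem}
\begin{proof}
Write $2\rho_\ell-1=\cos t_\ell$. In the variables $\cos t_\ell$, the Hessian of $\sin t_r\sin t_k\pm\cos t_r\cos t_k$ has negative diagonal and determinant $\sin^2(t_r\mp t_k)/(\sin t_r\sin t_k)^2\ge0$. Hence $\Ham-2\gamma(1-|\kappa|)w_rw_k$ is concave in $\rho$. Also $2\hat w_r\hat w_k\le(w_k/w_r)\hat w_r^2+(w_r/w_k)\hat w_k^2$. The right side is a concave quadratic in $\hat\rho$, and equality holds at $\hat\rho=\rho$. Since $w\le\frac12$, the claim follows.
\end{proof}

Index $2\times2$ matrices by $\{0,1\}$. Let $P_i$ project onto the basis vector $e_i$, put $P:=P_1$, and let $J$ multiply the diagonal of a matrix by $\kappa$. In terms of $S:=\left(\begin{smallmatrix}1-\rho&\phi^+\\ \phi^-&\rho\end{smallmatrix}\right)$, the system \eqref{ham} reads
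\begin{equation}\label{mat}
S_\ell'=[M_\ell,S_\ell],\qquad M_\ell=\gamma\,\overline{JS_k},\qquad (1-P_{\tau_0})S_\ell(0)=S_\ell(1)(1-P_{\tau_1})=0 .
\end{equation}
In formulas about a general line $\ell$, the letter $k$ denotes a line crossing it. With the \emph{rates} $\nu^+:=M^{10}$ and $\nu^-:=M^{01}$, the entries satisfy
\begin{equation}\label{comp}
\rho'=\nu^+\phi^+-\nu^-\phi^-,\qquad (\phi^\pm)'=\pm\big((M^{00}-M^{11})\phi^\pm+(2\rho-1)\nu^\mp\big).
\end{equation}
Given $M$, the solution on one line is
\begin{equation}\label{bridge}
S=\ff\fg^T/\mathcal Z,\qquad \ff'=M\ff,\quad \ff(0)=e_{\tau_0},\qquad \fg'=-M^T\fg,\quad \fg(1)=e_{\tau_1},
\end{equation}
where $\mathcal Z:=\fg\cdot\ff$ is constant. We use \eqref{bridge} to define $S$ at every position for every \emph{allowed} type: all four in case (B), and the one that occurs in case (A).

\begin{lem}\label{l:line}
Suppose $|M|\le C$ and $\mathcal Z\ge1/C$, and let $X(s)$ be traceless matrices. Then each entry of $X(s)$ is a linear combination, possibly an integral, with total weight at most $C$, of entries of the \emph{residuals}
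\[
X(t)-X(0)-\int_0^t[M,X],\qquad (1-P_{\tau_0})X(0),\qquad X(1)(1-P_{\tau_1}).
\]
\end{lem}
\begin{proof}
Let $\Phi'=M\Phi$ with $\Phi(0)=1$. By Duhamel's formula, $X(s)-\Phi(s)X(0)\Phi(s)^{-1}$ is such a combination. Modulo such combinations, the second residual gives $X(0)=e_{\tau_0}z^T$ for a vector $z$, and the third gives $z=t\,\fg(0)$ for a scalar $t$. Taking the trace gives $t\mathcal Z=0$.
\end{proof}

The \emph{level $L$ system} is \eqref{mat} with $(p^L,q^L)$ in place of $(p,q)$. To solve it with uniform bounds, we need a comparison profile.

\begin{lem}\label{l:prof}
For each small $\e>0$ and all large $L$, there are functions $\rho^0_\ell\in[0,1]$ on the level $L$ lines, with end values $\tau_0,\tau_1$, such that $(\rho^0_r)'=-(\rho_k^0)'=:u^0$ and $|u^0|\le C_\e$. Each $\rho^0_\ell$ is monotone on $[0,\e]$ and on $[1-\e,1]$, and $w^0_\ell\ge1/C_\e$ in between.
\end{lem}
\begin{proof}
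In case (A) take $u^0=-1$. In case (B), fix a small $\e_0$ and let $\e\ll\e_0^2$. Let $\chi$ be continuous with $\chi(0)=1$, of slope $-\e_0^{-2}$ on $[0,\e]$, linear on $[\e,\e_0]$, and zero afterwards. Put $\bar\rho_r=-\partial_y\mathbf g$, $\bar\rho_k=\partial_x\mathbf g$, and
\[
\tilde\rho(s)=\bar\rho(s)+\chi(s)(\tau_0-\bar\rho(0))+\chi(1-s)(\tau_1-\bar\rho(1)),\qquad \tilde u=\tilde\rho_r'-\tilde\rho_k'+\partial_{xy}\mathbf g .
\]
By (B), integrating $\tilde u$ along a row, or $-\tilde u$ along a column, reproduces $\tilde\rho$ up to a uniform $o(1)$.

Outside the four $\e\times\e$ corner squares, $\tilde u$ drives each density strictly away from its boundary value within distance $\e$ of an end. Inside these squares, redefine $\tilde u$ to be $\pm1$ if that sign drives both crossing densities away from their boundary values, and $0$ otherwise. Both states have positive density along each side. Hence the densities obtained by integrating from either end have the stated properties up to $s=\frac12$.

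The remaining errors $d_r=\tau_1-\tau_0-\int\tilde u\,dk$ and $d_k=\tau_0-\tau_1-\int\tilde u\,dr$ are $O(\e/\e_0^2)$. They have a common integral $d$, because paths are conserved. With $B=3\cdot\mathbf 1_{[1/3,2/3]}$, set
\[
u^0=\tilde u+d_rB(x)+d_kB(y)-d\,B(x)B(y).
\]
This has the exact line integrals. The correction is small and vanishes near the corners, so the other properties persist.
\end{proof}

\begin{lem}\label{l:exist}
The level $L$ system has a solution $S^L$ with nonnegative entries such that, for all allowed types, $\mathcal Z\ge1/C$, $S^L$ is bounded by $C$ and $C$-Lipschitz in $(x,y)$, and
\[
w^2\ge s(1-s)/C\qquad\text{when }\min(s,1-s)\ge L^{-\alpha/2}.
\]
\end{lem}
\begin{proof}
\emph{Step 1: regularization.} Add $z\in(0,1)$ to both rates. Suppose the crossing lines have $0\le\phi^\pm\le N$. The Riccati equation for $\ff_1/\ff_0$ gives $\ff_1/\ff_0\ge\min(s,N^{-1/2})/C_z$. The same holds for $\fg_0/\fg_1$ with $1-s$ in place of $s$. So $\phi^+=(\ff_1/\ff_0+\fg_0/\fg_1)^{-1}\le C_z\sqrt N$, and likewise for $\phi^-$.

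For large $N$, the map \eqref{bridge} therefore preserves the bound $N$. Its output is Lipschitz along lines. It is Lipschitz across lines if its input is Lipschitz along them. Schauder's theorem gives a solution. We now bound it uniformly in $L$ and small $z$.

\emph{Step 2: an energy estimate.} Let $j_\ell:=z(\phi_\ell^++\phi_\ell^-)$. Integrate $((\rho-\rho^0)\theta)'$ over all lines. There are no boundary terms, since $\theta$ diverges only logarithmically. Using $(\rho^0-\rho)(1-2\rho)\ge(w^0)^2-2w^2$ and writing $E:=(w^0/w)^2$, we get
\[
\iint\Big(j\psi\tanh\psi-2j+\frac j2(E_r+E_k)-u^0\psi\Big)dr\,dk+\iint j_\ell\Big(\theta\tanh\theta-1+\frac E2\Big)ds\,d\ell\le C .
\]
We have $\frac j4(E_r+E_k)\ge\gamma w_r^0w_k^0\cosh\psi$. This absorbs $u^0\psi$ at the cost $C_\e+|u^0|\log(1/(w_r^0w_k^0))$. The cost has integral at most $C_\e$, by the monotonicity in Lemma \ref{l:prof}. Hence
\begin{equation}\label{energy}
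\iint j\,(1+|\psi|+E_r+E_k)\,dr\,dk+\iint j_\ell\,(|\theta|+E)\,ds\,d\ell\le C_\e .
\end{equation}
Apply this first with one fixed $\e$. Since $j\le\gamma e^{|\psi|}$, the functions $j$ are uniformly integrable. Since $j_\ell\le ze^{|\theta|}$, we have $\iint j_\ell\to0$ as $z\to0$. Since $\int|\tau_1-\tau_0|\,d\ell\le2\iint j+\iint j_\ell$, we have $\iint j\ge1/C$.

\emph{Step 3: most lines are good.} Now take $\e$ small. On $[\e,1-\e]^2$, \eqref{comp} gives $|(\log\phi^\pm)'|\le\gamma+(j+j_\ell)/w^2$. Also $\phi^\pm_k/\phi_r^\pm\le j/(\gamma w_r^2)$, and symmetrically. By \eqref{energy} and Markov's inequality, there are numbers $t^\pm$ such that $|\log\phi_\ell^\pm-t^\pm|\le C_\e$ on $[\e,1-\e]$ for all lines outside a set of measure $C\e$. Call these lines \emph{good}.

By uniform integrability, crossings of good lines in $[\e,1-\e]^2$ carry at least half of $\iint j$. Together with $w\le\frac12$, this gives $|t^++t^-|\le C_\e$. Shift $\theta$ by a constant so that $|t^\pm|\le C_\e$. The two added rates are rescaled by this shift. They still tend to zero, because $\iint j_\ell$ does.

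\emph{Step 4: all lines.} Unless $\tau_1-\tau_0=\pm1$, the function $\phi^\pm$ vanishes at an end of the line. If $\tau_1-\tau_0=\pm1$, then $\int\nu^\pm\phi^\pm\ge1$. By \eqref{comp},
\begin{equation}\label{supb}
\sup_s\phi^\pm\le C\int\nu^\mp+C\,\mathbf 1_{\{\tau_1-\tau_0=\pm1\}}\Big(\int\nu^\pm\Big)^{-1}.
\end{equation}
The last term is at most $C_\e$. For lines positioned in $[\e,1-\e]$, this follows from Step 3. Consider a row at height $y<\e$. By uniform integrability, most good columns satisfy $|\rho_k-\tau_0|\le\frac12$ on $[0,\e]$. For those, \eqref{comp} gives $S_k^{\tau_0,1-\tau_0}(y)\ge1/C_\e$. This bounds both integrals $\int\nu^\pm$ from below in case (B), and the required one in case (A). The other three sides are symmetric. We also get $\mathcal Z\ge1/C_\e$.

Let $N_*$ be the supremum of all $\phi^\pm$. Apply \eqref{supb} first to the lines positioned in $[\e,1-\e]$ and then to all lines. This gives $N_*\le C_\e+C\e N_*$, so $N_*\le C$ for a fixed small $\e$. The Lipschitz bounds follow from \eqref{bridge}.

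For the lower bound on $w$, note that $e^{\gamma s}\ff_i$ is nondecreasing and $e^{-\gamma s}\fg_i$ is nonincreasing. In case (A) this gives $S^{\tau_0\tau_1}\ge1/C$. So $\nu^-\ge1/C$ on rows and $\nu^+\ge1/C$ on columns.

In case (B), say that a line \emph{mixes} if both rates have integral at least $1/C$ over each of $[0,\frac13]$ and $[\frac23,1]$. On such a line, $S^{\tau_0,i}\ge1/C$ on $[0,\frac23]$ and $S^{i,\tau_1}\ge1/C$ on $[\frac13,1]$, for $i=0,1$. Lines positioned in $[\e,1-\e]$ mix by Step 3. Every boundary interval of length at least $L^{-\alpha/2}$ carries both states with density at least $1/C$. It follows that all lines mix, and then that both rates have average at least $1/C$ on all intervals of such length.

In both cases, $w^2=\ff_0\ff_1\fg_0\fg_1/\mathcal Z^2$ now has the stated bound. Finally, let $z\to0$ along a subsequence.
\end{proof}

Any subsequential limit of $S^L$ is a regular solution of \eqref{ham}. For two regular solutions, integrating $((\rho-\tilde\rho)(\theta-\tilde\theta))'$ gives
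\[
\iint(\Ham_\psi-\tilde\Ham_\psi)(\psi-\tilde\psi)-(\Ham_\rho-\tilde\Ham_\rho)\cdot(\rho-\tilde\rho)=0 .
\]
The function $\Ham$ is strictly convex in $\psi$ and strictly concave in $\rho$. So $\rho=\tilde\rho$ and $\psi=\tilde\psi$ almost everywhere, and $\theta-\tilde\theta$ is constant. After bounded shifts of $\theta$, we may thus assume that $S^L\to S$ uniformly.

We turn to the linearized equation, with the boundary conditions of \eqref{mat}:
\begin{equation}\label{lin}
X_\ell'=[M_\ell,X_\ell]+\gamma[\overline{JX_k},S_\ell]+f_\ell[P,S_\ell],\qquad \tr X_\ell=0 .
\end{equation}
Here $f_\ell$ vanishes on rows and is a smooth function $f(x,y)$ on columns. For $f=0$, the shift of $\theta$ gives the solution $[P,S]$.

\begin{lem}\label{l:lin}
Let $X$ be a bounded solution of \eqref{lin} for the limiting system. Then
\[
\iint fX_k^{11}\,dk\,dy=\sup_{v\in\mathcal V}\Big\{2\iint f\,\partial_xh_v-Q(v)\Big\}.
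\]
If $f=0$, then $X$ is a constant multiple of $[P,S]$.
\end{lem}
\begin{proof}
The quantity $\tr(XS)$ is constant along lines and vanishes at $s=0$. So $X$ is tangent to the rank one projections, and is described by
\begin{equation}\label{coord}
\eta^*:=X^{11},\qquad\vartheta:=\tfrac12\big(X^{01}/\phi^+-X^{10}/\phi^-\big).
\end{equation}
Regularity and the boundary conditions show that $\vartheta$ is bounded. The pair solves the linearization of \eqref{ham}. That is, $\eta^*$ is generated by $v^*:=j(\vartheta_r-\vartheta_k)+\Ham_{\psi\rho}\cdot\eta^*\in\mathcal V$, and
\[
\vartheta_\ell'=-\overline{\Ham_{\rho_\ell\rho}\cdot\eta^*+\Ham_{\rho_\ell\psi}(\vartheta_r-\vartheta_k)}-f_\ell .
\]
For $v\in\mathcal V$, integrate $(\eta\vartheta)'$ over all lines. All terms are integrable, because $|\eta|\le Cw^2$ and $1/j\in L^1$. With $Q(\cdot,\cdot)$ the bilinear form of $Q$, the result is
\begin{equation}\label{weak}
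Q(v,v^*)=\iint f\,\partial_xh_v .
\end{equation}
Since $Q\ge0$, the supremum is attained at $v^*$. If $f=0$, then $Q(v^*)=0$, so $\eta^*=0$ and $\vartheta_r=\vartheta_k$. Then $\vartheta'=0$, and $\vartheta$ is almost everywhere one constant. Lemma \ref{l:line} extends the conclusion to all allowed types.
\end{proof}

\begin{lem}\label{l:stab}
Let $X$ be traceless and bounded by $C$ on the level $L$ lines. Suppose that, outside a set of lines of measure $\varrho$, it satisfies the boundary conditions and the integrated form of \eqref{lin} with $f=0$, up to errors at most $\varrho$. Then $|X-z[P,S^L]|\le C\varrho$ outside that set, for some $z\in\mathbb R$.
\end{lem}
\begin{proof}
Suppose not. Subtract the best multiple of $[P,S^L]$, normalize, and set $X=0$ on the exceptional lines. We obtain a sequence with $L\to\infty$ and errors $o(1)$, whose supremum norm and distance from the multiples of $[P,S^L]$ both equal one. Along lines, $X$ is Lipschitz up to $o(1)$.

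For each position and allowed type, let $\tilde X_\ell$ be the derivative of \eqref{bridge} when $M$ moves in the direction $\gamma JX_k$. It is bounded, Lipschitz along lines, and Lipschitz across lines up to $o(1)$. By Lemma \ref{l:line}, $X=\tilde X+o(1)$ off the exceptional lines. A subsequence of $\tilde X$ converges uniformly. By weak convergence of the types, the limit solves \eqref{lin} with $f=0$. By Lemma \ref{l:lin} it is a multiple of $[P,S]$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:gff}}

\subsection{Proof of Theorem \ref{t:main}}
On the lattice, $S_\ell(s)$ means $S^L$ at the corresponding rescaled point. We tilt the model by $\exp\sum_{\ell,s}\lambda_\ell(s)n_\ell(s)$, where
\[
|\lambda|:=\max_\ell\sum_s|\lambda_\ell(s)|\le L^{-2/5}.
\]
All bounds are uniform in $\lambda$. Put $\err:=L^{-3/4}$.

The \emph{letter} $\sigma^{ij}_\ell(s)$ is the operator on edge $s$ of $\ell$ that receives state $i$ and emits state $j$. Write $\sigma^+=\sigma^{01}$ and $\sigma^-=\sigma^{10}$, and call these \emph{defects}. We identify $\sigma^{00}$ with $1-\sigma^{11}$, and let $\sigma_\ell(s)$ be the matrix of letters.

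Polynomials in the letters are commutative. For a monomial $Y$, let $\av Y\ge0$ be the tilted partition function with its letters inserted, divided by the one without them. On a single edge the tilt acts first, and the letters follow in a fixed order. Extend $\av\cdot$ linearly, and set $N(d):=\max_{\deg Y\le d}\av Y$ over monomials. A polynomial is \emph{bounded} if its degree and the sum of its absolute coefficients are at most $C$. It \emph{nearly avoids} $\ell$ if the monomials with a letter on $\ell$ contribute at most $C\err$ to that sum.

A line $k$ reaches its crossing with $\ell$ through its edge $\ell-1$. The \emph{relations on $\ell$} are the entries of $(1-P_{\tau_0})\sigma_\ell(0)$, of $\sigma_\ell(L)(1-P_{\tau_1})$, and of
\begin{equation}\label{eom}
\sigma_\ell(t)-\sigma_\ell(0)-c\sum_{k\le t}[J\sigma_k(\ell-1),\sigma_\ell(k-1)]-\sum_{1\le s\le t}\lambda_\ell(s)[P,\sigma_\ell(s)] .
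\end{equation}

\begin{lem}\label{l:eom}
If $\Rel$ is a relation on $\ell$ and $Y$ is a monomial of degree $d$ with no letter on $\ell$, then $|\av{\Rel Y}|\le C(\err+d/L)N(d+2)$.
\end{lem}
\begin{proof}
The boundary relations give zero. The vertex operator is $1+cV$, where
\[
V=\sigma_\ell^+\sigma_k^-+\sigma_\ell^-\sigma_k^++\kappa(\sigma^{00}_\ell\sigma_k^{00}+\sigma^{11}_\ell\sigma_k^{11}).
\]
Inserting an operator $O$ after the vertex is the same as inserting $(1+cV)^{-1}O(1+cV)$ before it. For $O=\sigma^{ij}_\ell$ this is $\sigma^{ij}_\ell+c[J\sigma_k,\sigma_\ell]^{ij}+O(c^2)$. In the same way, the tilt on one edge adds $\lambda[P,\sigma_\ell]^{ij}+O(\lambda^2)$. Now sum along $\ell$. The order of letters matters at no more than $d$ crossings, and each of these has coefficient $O(c)$.
\end{proof}

A corner has sign $+$ if its row passes from $0$ to $1$, and sign $-$ otherwise. Its \emph{class} consists of its sign and the types of its two lines. Put $\beta:=\min(\alpha/10,1/50)$. A configuration, possibly with defects, is \emph{typical} if in every rectangle the number of corners of each class is within $CL^{1-\beta/12}$ of $L\iint j^\pm$. The integral is taken at level $L$, over the rectangle and the given types.

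A single defect has correlation zero, so it must be compensated. Given polynomials $R^\pm$, let $\Gamma$ multiply the $01$ entry of a matrix by $R^-$ and the $10$ entry by $R^+$. Set
\[
D_\ell(s):=\Gamma\sigma_\ell(s)-S_\ell(s).
\]
Let $\mu_i$ be the maximum of $|\av Z|$ over products $Z$ of $i$ entries of such matrices on distinct lines. In particular $\mu_0=1$.

\begin{prop}\label{p:key}
\begin{itemize}
\item[(a)] We have $N(d)\le C^d\exp(L^{1-2\beta})$. For a monomial $Y$ of degree at most $L^{1-\beta}$, atypical configurations contribute at most $\exp(-L^{1-\beta})$ to $\av Y$.
\item[(b)] We have $N(d)\le C^d$. There are a fixed integer $K\ge2$ and bounded polynomials $R^\pm$, nearly avoiding every line, such that
\[
\mu_K\le C\err,\qquad |\av{(1-R^+R^-)X}|\le C\err\quad\text{for every bounded }X.
\]
Moreover $R^-=\sum_{\ell\in B}\sigma^-_\ell(s_0)/\sum_{\ell\in B}\phi^-_\ell(s_0)$, for a set $B$ of at least $L^{3/4}$ rows and some $s_0\in[L/3,2L/3]$.
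\end{itemize}
\end{prop}

Part (a) is proved in Section \ref{s:a}, and part (b) is deduced from it in Section \ref{s:b}. We now complete the proof of the theorem.

\emph{The hierarchy.} Let $1\le i<K$, let $Z$ be a product of $i-1$ entries as above, and put $X_\ell(s):=\av{D_\ell(s)Z}$. For $\ell$ not among the lines of $Z$, apply $\Gamma$ to \eqref{eom}, multiply by $Z$, and use Lemma \ref{l:eom}. The map $\Gamma$ respects the commutator, except for a factor $R^+R^-$ on the diagonal. By Proposition \ref{p:key}(b), that factor costs $O(\err)$. Substituting $\Gamma\sigma=S+D$ gives
\begin{multline}\label{hier}
X_\ell(t)-X_\ell(0)-c\sum_{k\le t}\big([JS_k,X_\ell]+[JX_k,S_\ell]\big)\\
=\av Z\sum_{1\le s\le t}\lambda_\ell(s)[P,S_\ell(s)]+O(\mu_{i+1}+|\lambda|\mu_i+\err).
\end{multline}
The boundary conditions hold up to $O(\err)$. The average of $X^{10}_\ell(s_0)$ over $B$ is also $O(\err)$, which bounds the number $z$ in Lemma \ref{l:stab}. That lemma therefore gives
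\[
\mu_i\le C(\mu_{i+1}+|\lambda|\mu_{i-1}+\err),\qquad 1\le i<K.
\]
Descending from $\mu_K\le C\err$, we get $\max_{2\le i\le K}\mu_i\le C(|\lambda|\mu_1+\err)$. Since $|\lambda|^2\le\err$, it follows that
\begin{equation}\label{mu}
\mu_1\le C(|\lambda|+\err),\qquad\mu_2\le C\err .
\end{equation}
Note that $\av{D^{11}_\ell(s)}$ is the tilted mean of $n_\ell(s)-\rho_\ell(s)$. Taking $\lambda=0$ proves the claims on $\Ex H_L$, since in case (A) the level $L$ system does not depend on $L$.

\emph{Tightness.} Let $F$ be the increment of $H$ over a horizontal or vertical segment of length $tL\ge1$. Up to sign, it is a sum of states on $tL$ distinct lines. Integrating \eqref{mu} over the tilts $e^{\lambda F}$ gives
\[
\log\Ex e^{\lambda(F-\Ex F)}\le CtL(\lambda^2+\err|\lambda|).
\]
This is bounded for $\lambda=\pm L^{-1/2}t^{-1/10}$. Kolmogorov's criterion gives tightness.

\emph{The limit.} For smooth $G$, put $f(x,y)=\int_x^1G(x',y)\,dx'$ and $F=L^{-1}\sum_{k,s}f(k/L,s/L)n_k(s)$. Then $F-\Ex F=\iint G(H_L-\Ex H_L)+O(1)$. Tilt by $e^{tF/\sqrt L}$ with $t\ne0$.

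By \eqref{hier} and \eqref{mu}, the matrices $t^{-1}\sqrt L\,\av{D_\ell}$ are bounded and solve \eqref{lin} at level $L$ up to $o(1)$. As in the proof of Lemma \ref{l:stab}, they converge along subsequences to solutions of the limiting equation. Let $\Sigma$ be the right side of \eqref{var}. Lemma \ref{l:lin} gives
\[
\frac d{dt}\log\Ex e^{t(F-\Ex F)/\sqrt L}\longrightarrow t\Sigma .
\]
The left side is bounded on compact sets of $t$, by \eqref{mu}. Hence $(F-\Ex F)/\sqrt L$ converges to a centered Gaussian of variance $\Sigma$. This identifies every limit point.\qed

\subsection{Proof of Theorem \ref{t:gff}}
In this subsection constants do not depend on $\gamma$, and $\|\cdot\|$ is the $L^2$ norm. Define
\[
\Lambda(\rho,t):=\sup_\psi\big(t\psi-\gamma^{-1}\Ham(\rho,\psi)\big),\qquad \nabla_\gamma h:=(-\partial_yh,\ \partial_xh,\ -\gamma^{-1}\partial_{xy}h).
\]
By Lemma \ref{l:conc}, $\nabla^2\Lambda$ is positive definite.

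\emph{Step 1: a bulk solution.} Embed the square in a torus. Let $\chi$ be a cutoff that equals one near the square and is supported where $\h_\infty$ is smooth and non-frozen. We solve
\[
\nabla_\gamma^*\Big[\chi\big(\nabla\Lambda(\nabla_\gamma(\h_\infty+v))-\nabla\Lambda(\nabla_\infty\h_\infty)\big)+(1-\chi)\nabla_\gamma v\Big]=0 .
\]
The bracket equals $\mathsf A\nabla_\gamma v+O(\gamma^{-1}+|\nabla_\gamma v|^2)$, where $\mathsf A$ is smooth, positive definite and independent of $\gamma$. If $\nabla_\gamma^*\mathsf A\nabla_\gamma v=\nabla_\gamma^*F$, then the energy estimates for $v$ and its derivatives give $\|\nabla_\gamma v\|_{H^4}\le C\|F\|_{H^4}$. The contraction principle thus gives a solution with $\|\nabla_\gamma v\|_{H^4}\le C/\gamma$ and $v(0,0)=0$.

On the square, $\h_\gamma:=\h_\infty+v$ solves $\nabla_\gamma^*\nabla\Lambda(\nabla_\gamma\h_\gamma)=0$. Put $\rho=(-\partial_y\h_\gamma,\partial_x\h_\gamma)$ and $\psi=\partial_t\Lambda(\nabla_\gamma\h_\gamma)=O(1/\gamma)$. The equation says that $\partial_{xy}\psi=\partial_x\Ham_{\rho_k}-\partial_y\Ham_{\rho_r}$. This is the compatibility condition for $\theta_r,\theta_k$. We obtain a solution $\bar S$ of the differential equations in \eqref{mat}, with a single type and no boundary conditions.

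\emph{Step 2: boundary conditions.} On each line, write $\bar S=\bar\ff\bar\fg^T$ with $\bar\ff'=M\bar\ff$ and $\bar\fg'=-M^T\bar\fg$. Let $\Phi$ be the propagator over $[0,1]$. Define the type densities of rows, and likewise of columns, by
\[
p_{ij}:=\bar\ff_i(0)\,\Phi_{ji}\,\bar\fg_j(1).
\]
The matrices \eqref{bridge} then satisfy $\sum_\tau p_\tau S^\tau=\bar S$, so they form the regular solution for these densities. Further, $p$ is the law of the endpoints of a two state Markov chain with jump rates $j^+/(1-\rho_r)$ and $j^-/\rho_r$, both of order $\gamma$. Hence $|\det p|\le e^{-\gamma/C}$ and $p_\tau\ge1/C$. Round these densities, and change $O(1)$ edges to conserve paths. This gives boundary conditions of kind (B) with limit shape $\h_\gamma$.

\emph{Step 3: the variance.} Let $X$ solve \eqref{lin}, with $f$ obtained from $G$ as before. Its type average $\bar X$ solves the same differential equation around $\bar S$. Also $\bar X^{11}$ equals $-\partial_yh^*$ on rows and $\partial_xh^*$ on columns, where $h^*:=h_{v^*}\in H^1_0$. The variance in \eqref{var} is $\iint Gh^*$.

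The function $\omega:=\tr(\bar X\bar S)$ is constant along lines, and $\bar X-\omega(2\bar S-1)$ is tangent to the rank one projections. Define $\vartheta$ from $\bar X,\bar S$ by \eqref{coord}. Subtracting a multiple of $[P,S]$, we may assume that $\vartheta_r$ has mean zero. The equations in the proof of Lemma \ref{l:lin} then hold up to $O(\gamma(|\omega_r|+|\omega_k|))$. For $h=h^*$ or $h\in C_c^\infty$, the identity \eqref{weak} becomes
\begin{equation}\label{gffweak}
\gamma\iint\nabla_\gamma h\cdot\nabla^2\Lambda(\nabla_\gamma\h_\gamma)\nabla_\gamma h^*=\iint Gh+O(\gamma\|\omega\|\,\|\nabla_\gamma h\|).
\end{equation}
The same equations bound $\vartheta_r-\vartheta_k$, $\vartheta_r'$ and $\vartheta_k'$. So $\|\vartheta\|\le C\gamma(1+\|\nabla_\gamma h^*\|+\|\omega\|)$.

Now $-\omega$ is the variation, at fixed $p$, of $\det\bar S=\det\Phi\cdot\det(p_{ij}/\Phi_{ji})$. Hence $\omega$ is $\det p$ times the variation of $\log(\Phi_{00}\Phi_{11}/(\Phi_{01}\Phi_{10}))$. The variation of $\log\Phi_{\tau_1\tau_0}$ is $\int\tr((\gamma J\bar X_k+f_\ell P)S^\tau)\,ds$, and $0\le S^\tau\le C\bar S$ entrywise. Combining these bounds, we get
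\[
\|\omega\|\le Ce^{-\gamma/C}(1+\|\nabla_\gamma h^*\|).
\]
Taking $h=h^*$ in \eqref{gffweak} shows that $\gamma\nabla_\gamma h^*$ is bounded in $L^2$. The mixed derivatives $\partial_t\partial_\rho\Lambda$ vanish at $t=0$. So every weak limit $h_\infty^*\in H_0^1$ of $\gamma h^*$ solves $-\operatorname{div}(\nabla^2\mathfrak s(\nabla\h_\infty)\nabla h^*_\infty)=G$. Thus $\gamma\iint Gh^*\to\iint Gh^*_\infty$, as claimed.\qed

\section{Proof of Proposition \ref{p:key}(a)}\label{s:a}

The tilt changes weights by a factor of at most $\exp(2L^{3/5})$, so we ignore it in Steps 1 and 2. Put $\zeta=L^{-5\beta}$ and $\Omega=[\zeta,1-\zeta]^2$, and let $(\rho,\theta)$ be the level $L$ solution. Let $\theta^\zeta$ equal $\theta$ on $[\zeta,1-\zeta]$, extended by constants, and put $\psi^\zeta=\theta_r^\zeta-\theta_k^\zeta$. By Lemma \ref{l:exist},
\begin{equation}\label{thb}
e^{2|\theta^\zeta|}+|(\theta^\zeta)'|\le C/\max(s(1-s),\zeta).
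\end{equation}
For fixed types, $\theta^\zeta$ is $C\zeta^{-2}$-Lipschitz, and so is $\Ham_\rho$ on $\Omega$. For densities $\hat\rho_\ell(s)\in[0,1]$, define
\[
\cG(\hat\rho):=\iint\Ham(\hat\rho,\psi^\zeta)\,dr\,dk+\int\Big(\int_0^1\hat\rho\,(\theta^\zeta)'\,ds-\tau_1\theta^\zeta(1)+\tau_0\theta^\zeta(0)\Big)d\ell .
\]
By \eqref{thb}, the complement of $\Omega$ contributes $O(\zeta^{1/2})$ to the two double integrals. Integration by parts, \eqref{ham} and Lemma \ref{l:conc} give
\begin{align}
\cG(\rho)&=\iint_\Omega(\Ham-u\psi)+O(\zeta^{1/2}),\label{G1}\\
\cG(\hat\rho)&\le\cG(\rho)+C\zeta^{1/2}-C^{-1}I_1,\qquad I_1:=\iint_\Omega\min(w_r,w_k)|\hat\rho-\rho|^2.\label{G2}
\end{align}

\emph{Step 1: lower bound on the partition function $Z_L$.} We use \cite[Theorem 1.1]{AO17}. Let $\mathsf p,\mathsf q$ be multiaffine real stable polynomials with nonnegative coefficients $\mathsf p_E,\mathsf q_E$. Then, for any $x_e\in[0,1]$,
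\[
\sum_E\mathsf p_E\mathsf q_E\ge\prod_ex_e^{x_e}(1-x_e)^{1-x_e}\cdot\inf_{z>0}\frac{\mathsf p(z)}{\prod z_e^{x_e}}\cdot\inf_{z>0}\frac{\mathsf q(z)}{\prod z_e^{x_e}} .
\]
Orient occupied edges rightward or upward, and empty edges the other way. The two incoming edges at a vertex, and also the two outgoing edges, have generating polynomial
\[
a(z_1z_2+z_3z_4)+b(z_1z_4+z_2z_3)+c(z_1z_3+z_2z_4).
\]
Its Hessian has eigenvalues $a+b+c$, $a-b-c$, $b-a-c$ and $c-a-b$. Exactly one is positive, so the polynomial is real stable. Fixing boundary edges preserves stability.

Let $\mathsf p$ and $\mathsf q$ be the products of these polynomials over the even and the odd vertices, where $E$ is the set of edges pointing to even vertices. Let $\Ent$ denote Shannon entropy. The weighted AM--GM inequality gives the Bethe bound
\begin{equation}\label{bethe}
\log Z_L\ge\sum_v\Big(\Ent\pi_v+\pi_v(\log\text{weight})-\frac12\sum_{e\ni v}\Ent\pi_e\Big),
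\end{equation}
for any laws $\pi_v$ on vertex states whose edge marginals $\pi_e$ are consistent and respect the boundary conditions.

Identify each vertex with a cell of side $1/L$. Let $\pi_e(1)$ be the average of $\rho$ over the side of the cell that $e$ crosses. For cells in $\Omega$, give the two corners the masses $\pi^\pm=L\iint_{\rm cell}j^\pm$. For other cells, use the positive and negative parts of $L\iint_{\rm cell}u$. Distribute the remaining mass so that, given no corner, the row and column are independent with the required marginals. All these masses are nonnegative.

Each cell outside $\Omega$ contributes at least $-CL^{-1}\log L$ to \eqref{bethe}. By Taylor expansion, a cell in $\Omega$ contributes
\[
\sum_\pm\pi^\pm\log\frac{e\,c\,w_rw_k}{\pi^\pm}+\kappa c\big(\rho_r\rho_k+(1-\rho_r)(1-\rho_k)\big)+O(c^2\zeta^{-2})=\frac{\Ham-u\psi}L+O(c^2\zeta^{-2}).
\]
By \eqref{G1}, we get $\log Z_L\ge L\cG(\rho)-CL\zeta^{1/2}\ge-CL$. In particular, configurations exist.

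\emph{Step 2: upper bound.} Fix a monomial with $d$ defects. Its diagonal letters may be dropped. A configuration is determined by its corners, so those with $n$ corners have total weight at most $e^{CL}(e\gamma L/n)^n$. This settles the case $d\ge L$. It also lets us discard configurations with more than $CL$ corners.

Let $m=\lfloor L\zeta^4\rfloor$. Split the rows and the columns into bands of between $m$ and $2m$ consecutive lines. Two crossing bands form a block. In each block, record the number $n^\pm$ of corners of each class, and the fraction $\hat\rho$ of the rows, and of the columns, of each type that enter occupied. There are at most $\exp(C\zeta^{-8}\log L)$ records. Fix one.

Consider a block containing $t$ corners and defects in total, and a pair of types represented by $m_r$ rows and $m_k$ columns. Scan the vertices from the lower left. A corner of sign $\pm$ with these types is possible at no more than $V^\pm$ vertices, where
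\[
V^+=(m_r(1-\hat\rho_r)+t)(m_k\hat\rho_k+t),\qquad V^-=(m_r\hat\rho_r+t)(m_k(1-\hat\rho_k)+t),
\]
and each factor is capped at $2m$. The configuration is determined by which of the successive opportunities are used. So the number of configurations with the given record is at most $\prod(eV^\pm/n^\pm)^{n^\pm}$, the product running over blocks and classes.

Scanning backward from the upper right gives the same bound with $V^\mp$. Taking the geometric mean, we may use
\[
V:=\sqrt{V^+V^-}=m_rm_k\hat w_r\hat w_k+O(m^{3/2}t^{1/2})
\]
for both signs. The number of $a$ vertices is $m_rm_k(\hat\rho_r\hat\rho_k+(1-\hat\rho_r)(1-\hat\rho_k))+O(mt)$. With $\psi^\zeta$ evaluated at one point of the block,
\[
n^\pm\log\frac{ecV}{n^\pm}\le cVe^{\pm\psi^\zeta}\mp n^\pm\psi^\zeta-\Big(\sqrt{n^\pm}-\sqrt{cVe^{\pm\psi^\zeta}}\Big)^2 .
\]
Let $LI_2$ be the sum of the last squares over all blocks and classes.

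Up to $O(L\zeta)$, the terms $\mp n^\pm\psi^\zeta$ add up to $-\sum\theta^\zeta_\ell\cdot(\text{jump of }n_\ell)$, summed over lines and their corners. Summation by parts along each line turns this into $L$ times the second term of $\cG(\hat\rho)$, plus a term $\pm\theta^\zeta$ for each defect. Since $\sum t\le CL$, the Cauchy--Schwarz inequality and \eqref{thb} bound all the discretization errors by $CL\zeta$. By \eqref{G2} and Step 1, the record contributes at most
\begin{equation}\label{rec}
\exp\Big(CL\zeta^{1/2}+\sum_{\rm defects}|\theta^\zeta|-C^{-1}L(I_1+I_2)\Big)
\end{equation}
to $\av Y$.

Suppose $d\le L^{1-\beta}$. The defects cost at most $Cd\log L$, so the records with $I_1+I_2>L^{-\beta/2}$ are negligible. For the other records, $\iint|\hat\rho-\rho|\le CL^{-\beta/4}$, because $\iint_\Omega1/w\le C$. The function $e^{|\psi^\zeta|}$ is bounded in $L^{3/2}$, so H\"older's inequality gives
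\[
\iint|\hat w_r\hat w_k-w_rw_k|\,e^{|\psi^\zeta|}\le CL^{-\beta/12}.
\]
With the bound on $I_2$, this yields $\sum|n^\pm-L\iint_{\rm block}j^\pm|\le CL^{1-\beta/12}$. Such configurations are typical. This proves the second claim of (a).

\emph{Step 3: moving defects.} Fix a small $\e>0$. If no defect is within $\e L$ of an end of its line, then $|\theta^\zeta|\le C_\e$ at the defects, and \eqref{rec} gives the first claim of (a). We reduce to this case.

Let $Y$ be a product of defects, and let $Y'$ range over the monomials obtained by deleting one letter of $Y$. Then
\begin{equation}\label{slide}
\av{\sigma^\pm_\ell(s)Y}\le C\av{\sigma^\pm_\ell(t)Y}+Cc\sum_k\av{\sigma_k^\pm(\ell-1)Y}+C\max\av{Y'},
\end{equation}
where $k$ runs over the lines crossing $\ell$ between $s$ and $t$. The first term can be omitted if $Y$ has a letter on edge $t$ of $\ell$.

To see this, conjugate $\sigma_\ell^\pm$ by a vertex operator. It changes by $O(c)$ times terms of the form $\sigma^\pm_\ell$ or $\sigma_k^\pm$ multiplied by a diagonal projection. The tilt contributes a bounded total factor. When a moving defect meets another defect, their product is zero or a projection, and we stop. Gronwall's inequality now gives \eqref{slide}.

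Let $N_i$ be the largest correlation of at most $d$ defects, of which at most $i$ are within $\e L$ of an end. Moving one such defect inward by \eqref{slide} gives $N_i\le CN_{i-1}+C\e N_i$. For small $\e$, this gives $N_d\le C^dN_0$.\qed

\section{Proof of Proposition \ref{p:key}(b)}\label{s:b}

Put $\delta=L^{-\beta/40}$, and now use bands of between $m$ and $2m$ lines with $m=\lfloor\delta L\rfloor$. A \emph{bundle} $B$ is the set of lines of one type in one band. It is \emph{large} if $|B|\ge m/4$. Every band contains a large bundle. Write
\[
\sigma_B(s):=\frac1m\sum_{\ell\in B}\sigma_\ell(s),\qquad S_B(s):=\frac1m\sum_{\ell\in B}S_\ell(s),
\]
and let $\sigma_B^\pm$ and $\phi_B^\pm$ be the off-diagonal entries of these matrices.

For a large constant $A$, give polynomials the submultiplicative norm $|X|:=\sum|\text{coefficient}|\,A^{\text{degree}}$. Constants may depend on $A$ unless we say otherwise. The \emph{generators} are:
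\begin{itemize}
\item[(i)] the constant $\delta$;
\item[(ii)] the sums $m^{-2}\sum_{r\in B,k\in B'}\big(\sigma_r^\pm(k-1)\sigma_k^\mp(r-1)-\phi_r^\pm\phi_k^\mp\big)$, for a row bundle $B$ and a column bundle $B'$;
\item[(iii)] the sums $m^{-1}\sum_\ell\Rel_\ell X_\ell$ over a subset of a band, where $\Rel_\ell$ is a relation on $\ell$ and $X_\ell$ is $1$ or a letter not on $\ell$.
\end{itemize}
Let $\|X\|$ be the infimum of $\sum|X_i|$ over representations $X=\sum g_iX_i$ with generators $g_i$. We write $X\approx X'$ if $\|X-X'\|\le C$. Note that $\|XX'\|\le\|X\||X'|$ and $\|X\|\le|X|/\delta$.

Define
\[
\cN:=\sup_dN(d)A^{-d}\ge1,\qquad\cN':=\sup_d(\err+d/m)N(d)A^{-d}.
\]
By part (a), $N(d)A^{-d}\le e^{-d}$ for $d\ge L^{1-\beta}$ once $A$ is large. Hence $\cN<\infty$ and $\cN'\le\delta\cN$.

\begin{lem}\label{l:gen}
For fixed $n$ and generators $g_1,\dots,g_n$, we have $|\av{g_1\cdots g_nX}|\le C(\delta^n\cN+\cN')|X|$.
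\end{lem}
\begin{proof}
We may take $X$ to be a monomial of degree $d\le L^{1-\beta}$. Suppose some $g_i$ is of kind (iii), and expand the other factors into monomials. Each monomial meets at most $d+C$ of the lines $\ell$ in $g_i$. Lemma \ref{l:eom} applies to the remaining lines, and we get the bound $C\cN'|X|$.

It remains to treat products of generators of kind (ii). Inserting $\sigma_r^\pm\sigma_k^\mp$ just before a vertex multiplies the weight by $c^{-1}\mathbf 1\{\text{corner of sign }\pm\}$ plus $c$ times another indicator. So each $g_i$ corresponds to a function of the configuration. This function is $O(L)$ always. On typical configurations it is at most $CL^{-\beta/12}\delta^{-2}\le\delta$.

The product of these functions agrees with the product of the operators, except in two cases. A vertex may be adjacent to a letter of $X$, which has total coefficient $O(d/m^2)$. Or a vertex may be repeated, and each repetition has coefficient $O(c^{-1}m^{-2})=O(\err)$. Both cases contribute at most $C\cN'|X|$. Part (a) disposes of the atypical configurations.
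\end{proof}

Choose a large row bundle $B$ through a block containing the center of the square, and let $s_0$ be the edge at which it enters that block. For now, define $\Gamma$ and $D_\ell$ using $R^\pm:=\sigma_B^\pm(s_0)/\phi_B^\pm(s_0)$.

\begin{lem}\label{l:rigid}
We have $R^+R^-\approx1$. For every line $\ell$, each entry of $D_\ell(s)$ is $\approx\sum_i\Rel_iX_i$. Here the $\Rel_i$ are relations on $\ell$, and the $X_i$ are multiples of bounded polynomials that nearly avoid $\ell$, with $\sum|X_i|\le C$. The sum nearly avoids every line other than $\ell$.
\end{lem}
\begin{proof}
\emph{Step 1: equations for bundles.} Using generators (i) and (iii), we can move an averaged letter a distance $O(m)$ along its line, even when it is multiplied by a letter on a crossing line. So we may evaluate the bundles of each block where they enter it. The generators then give
\begin{align}
\sigma_B(t)-\sigma_B(0)&\approx cm\sum_{B'}[J\sigma_{B'},\sigma_B],\label{b1}\\
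\sigma_B^\pm\sigma_{B'}^\mp&\approx\phi_B^\pm\phi_{B'}^\mp .\label{b2}
\end{align}
In \eqref{b1}, $B'$ runs over the bundles crossed before $t$. In \eqref{b2}, $B$ and $B'$ are any two crossing bundles. The boundary conditions also hold up to $\approx$. The matrices $S_B$ satisfy \eqref{b1} with an error $O(\delta^2)$ per block.

\emph{Step 2: the determinant.} The diagonal of \eqref{b1} involves only the products in \eqref{b2}. Hence $\sigma_B^{11}\approx S_B^{11}$.

Let $T(t)$ be $\sigma_B(0)$ plus the right side of \eqref{b1}, so that $T\approx\sigma_B$. Across one block, $\det T$ changes by $cm\sum_{B'}\tr(\operatorname{adj}T\,[J\sigma_{B'},\sigma_B])$ plus a term of norm $|\cdot|\le C\delta^2$. The trace vanishes identically if $T$ is replaced by $\sigma_B$. Summing over the $O(1/\delta)$ blocks gives $\det\sigma_B(t)\approx\det\sigma_B(0)\approx0$. Since $\det S_B=O(\delta)$, we conclude that
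\begin{equation}\label{b3}
\sigma_B^+\sigma_B^-\approx\phi_B^+\phi_B^- .
\end{equation}
In particular $R^+R^-\approx1$.

\emph{Step 3: the interior.} Fix $\e>0$. In this step constants depend on $\e$. For each block $\square$ in $[\e L,(1-\e)L]^2$, choose a large row bundle $B$, the same one along each band, and put $R^\pm_\square=\sigma^\pm_B/\phi^\pm_B$. By \eqref{b3}, $R_\square^+R_\square^-\approx1$. Multiplying \eqref{b2} by $R^\mp_\square$ gives
\[
\sigma_{B'}^\mp\approx\phi_{B'}^\mp R_\square^\mp
\]
for every column bundle $B'$ of the block. Using a large column bundle in \eqref{b2}, we get the same for every row bundle.

Now follow a large bundle between two interior positions $s<t$. The off-diagonal entries of \eqref{b1} become
\[
\phi_B^\pm(t)R^\pm_{\square(t)}-\phi_B^\pm(s)R^\pm_{\square(s)}\approx\sum_\square(\text{increment of }\phi^\pm_B\text{ across }\square)\,R^\pm_\square .
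\]
Subtract $R^\pm_{\square(s)}$ from each $R^\pm_\square$. The increments are $O(\delta)$ and $\phi_B^\pm\ge1/C$, so Gronwall's inequality gives $R^\pm_{\square(t)}\approx R^\pm_{\square(s)}$. Moving along a row band and then a column band, we get $R^\pm_\square\approx R^\pm$. Therefore $D_B:=\Gamma\sigma_B-S_B$ satisfies $\|D_B\|\le C_\e$ in all interior blocks.

\emph{Step 4: up to the boundary.} Since $R^+R^-\approx1$, \eqref{b1} implies
\[
D_B(t)-D_B(0)-\int_0^{t/L}[M,D_B]\approx cm\sum_{B'}[JD_{B'},\Gamma\sigma_B],
\]
where $M$ belongs to a line of $B$. Let $\mu=\max_{B,s}\|D_B(s)\|<\infty$. Lemma \ref{l:line} and Step 3 give $\|D_B(s)\|\le C_\e+C\e\mu$ for all $s$, if the band of $B$ is interior. A second application gives the same bound for every bundle. Choosing $\e$ small, we get $\mu\le C$.

\emph{Step 5: a single line.} The same computation on $\ell$ shows that, modulo relations on $\ell$,
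\[
D_\ell(t)-D_\ell(0)-\int_0^{t/L}[M,D_\ell]\approx c\sum_{k\le t}[JD_k(\ell-1),\Gamma\sigma_\ell(k-1)] .
\]
Use the relations on $\ell$ once more, to move $\sigma_\ell(k-1)$ to the start of the band of $k$. The sum over a complete band then involves $D_k$ only through the bundles $D_{B'}$. An incomplete band has norm $|\cdot|\le C\delta$. So the resulting sum is $\approx0$ by Step 4, and Lemma \ref{l:line} gives the representation.

The multipliers of the relations involve only $R^\pm$ and letters on crossing lines, and each crossing line has coefficient $O(c)$. This gives the avoidance properties.
\end{proof}

We can now prove that $N(d)\le C^d$. We claim that $\cN=1$ if $A$ is a large enough constant. Otherwise $\av Y=\cN A^d$ for a monomial $Y$ of some degree $1\le d\le L^{1-\beta}$. Deleting a diagonal letter does not decrease a correlation, so $Y$ consists of defects. By conservation of paths, it contains both a $\sigma^+$ and a $\sigma^-$.

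Below, $C_0$ denotes constants independent of $A$, and $o$ denotes terms $o(1)\cN A^d$. For any product $Y_1$ of $d-1$ defects,
\begin{equation}\label{repl}
\av{\sigma^\pm_\ell(s)Y_1}\le C_0\av{R^\pm Y_1}+C_0\cN A^{d-2}+o .
\end{equation}
Indeed, suppose first that $Y_1$ has no letter on $\ell$. We have $\sigma^+_\ell\approx\sigma_\ell^+R^-R^+=(\phi_\ell^++D^{01}_\ell)R^+$, and similarly for $\sigma^-$. By Lemmas \ref{l:rigid}, \ref{l:gen} and \ref{l:eom}, the term containing $D_\ell$ contributes $o$. If $Y_1$ has a letter on $\ell$, apply \eqref{slide} with $t$ the position of that letter. The first case then covers all but at most $d$ of the crossing lines, and those contribute $o$. This proves \eqref{repl}.

The polynomials $R^\pm$ are nonnegative combinations of defects with total coefficient at most $C_0$. So we may apply \eqref{repl} to a $\sigma^+$ and then to a $\sigma^-$ of $Y$. If $Y_2$ is the rest of $Y$, then $R^+R^-\approx1$ gives
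\[
\cN A^d\le C_0\av{R^+R^-Y_2}+C_0\cN A^{d-2}+o\le C_0\cN A^{d-2}+o .
\]
This is impossible when $A^2>2C_0$ and $L$ is large. Hence $N(d)\le A^d$.

Now double $A$, so that $\cN=1$ and $\cN'\le C\err$. Fix $K$ with $\delta^K\le\err$. By Lemma \ref{l:gen},
\begin{equation}\label{final}
|\av{X_1\cdots X_KX}|\le C\err\qquad\text{if }X_1,\dots,X_K\approx0\text{ and }X\text{ is bounded}.
\end{equation}
Let $W=1-R^+R^-\approx0$, and replace $R^+$ by $R^+(1+W+\dots+W^{K-1})$. The new $R^+$ is $\approx$ the old one, so Lemma \ref{l:rigid} still holds. Now $1-R^+R^-=W^K$, and \eqref{final} gives the required bound on it.

Finally, take a product of $K$ entries of matrices $D_\ell$ on distinct lines. From each entry in turn, subtract the sum of relations given by Lemma \ref{l:rigid}. The other factors nearly avoid its line, so by Lemma \ref{l:eom} each subtraction costs $O(\err)$. All $K$ factors are then $\approx0$, and \eqref{final} gives $\mu_K\le C\err$.\qed

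\end{document}
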